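# Rapidly decaying transparent potentials in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct nonzero real Schwartz potentials on $\mathbb R^3$ whose scattering amplitude vanishes at a given positive energy. This answers a question of Grinevich and Novikov. More generally, any bounded radial core has a Schwartz coating that produces any prescribed rapidly decreasing sequence of phase shifts. We also find the exact decay threshold in every dimension $d\ge2$: up to polynomial factors, nonzero radial transparent potentials of size $e^{-\omega(|x|)}$ exist if and only if $\int^\infty\omega(t)t^{-2}\,dt<\infty$.

## 1. Introduction

A real potential $V$ on $\mathbb R^d$ is *transparent at the energy $E>0$* if the scattering matrix of $-\Delta+V$ at $E$ is the identity. For radial $V$, this means that every phase shift $\delta_\ell$ vanishes modulo $\pi$. The best previous results are the following.

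- For $d=3$, the work of Regge, Newton and Sabatier [15, 11, 16] gives radial transparent potentials that decay like $|x|^{-3/2}$.
- For $d=2$, Grinevich and Novikov [4] constructed radial transparent potentials in the Schwartz class, using the two-dimensional $\bar\partial$ method.
- A transparent potential with exponential decay is zero. See Novikov [12] and Uhlmann–Vasy [18] for $d\ge3$, and [4] for $d=2$.
- Greenleaf, Kurylev, Lassas and Uhlmann [3] constructed coatings that make a core approximately transparent.

In their 2024 survey [5, §2], Grinevich and Novikov write: "The problem of constructing three-dimensional non-zero transparent potentials with rapid decay at infinity is still open." We solve this problem in two stronger forms.

A *core of radius $R_0$* is either a bounded real radial potential $V_0$ that vanishes for $|x|>R_0$, or the ball $|x|\le R_0$ with the Dirichlet condition.

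**Theorem 1.** *Let $d=3$ and $E>0$. Fix a core of radius $R_0$ and a real sequence $(\delta^*_\ell)_{\ell\ge0}$ that is $O(\ell^{-N})$ for every $N$. There is a real radial $W\in\mathcal S(\mathbb R^3)$, vanishing for $|x|\le R_0$, such that the core together with $W$ has the phase shifts $\delta_\ell^*$ modulo $\pi$ at energy $E$.*

A nonzero smooth core and $\delta^*=0$ give a nonzero transparent Schwartz potential on $\mathbb R^3$. The same radial profile is transparent in every odd dimension $d\ge3$.

The phase shifts of a radial Schwartz potential decrease rapidly modulo $\pi$, because its amplitude is smooth. Thus Theorem 1 characterizes the fixed-energy data of this class. It also shows that these data place no restriction on the potential in any given ball.

**Theorem 2.** *Let $d\ge2$ and $E>0$, and let $\omega:[0,\infty)\to[0,\infty)$ be nondecreasing.*

*(a) If $\int_1^\infty\omega(t)t^{-2}dt<\infty$, there is a nonzero real continuous radial potential, transparent at $E$, with $|V(x)|\le Ce^{-\omega(|x|)}$.*

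*(b) If the integral diverges, every bounded real radial potential that is transparent at $E$ and satisfies $\int_0^\infty r|V(r)|e^{\omega(r)}dr<\infty$ is zero.*

In particular, Novikov's uniqueness theorem becomes false if exponential decay is weakened to $e^{-|x|^\gamma}$ for any $\gamma<1$, or even to $e^{-|x|/\log^2|x|}$. We do not claim smoothness in (a), and (b) concerns radial potentials only. For data on an interval of energies, uniqueness under a quasi-analytic condition is noted in [14].

**Method.** The proof of Theorem 1 follows an idea of Kang, Li and Sakaguchi [7]. They cancel the polarization tensor of a nearly spherical conductor by giving its coating one parameter for each coefficient to be cancelled, and then applying the implicit function theorem at a neutral configuration.

Here there are infinitely many coefficients, and the linearized problem loses decay. Correcting phase shifts of size $\ell^{-2N}$ requires a tail of size $r^{-N-1}$, whose quadratic effect appears to be of size $\ell^{-2N}$ again. However, the tail oscillates like $e^{\pm2ir}$. This gains a factor $\ell^{-1/3}$, which gives both the Fredholm property and a bootstrap to the Schwartz class (§§2–4). An inner shell removes any smallness assumption on the core (§5).

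Theorem 2 uses a flow of potentials and complex angular momentum (§§6–7). By scaling, we take $E=1$ throughout.

## 2. Partial waves

The radial equation is

$$-\varphi''+\Big(\frac{\nu^2-1/4}{r^2}+V\Big)\varphi=\varphi,\qquad \nu=\nu_\ell=\ell+\frac{d-2}2.\tag{1}$$

For real $\nu\ge1/2$ put

$$u=\sqrt{\pi r/2}\,J_\nu(r),\qquad v=-\sqrt{\pi r/2}\,Y_\nu(r),\qquad w=v+iu.$$

Then $u'w-uw'=1$. We use these classical facts [19, 10]:

- $|w|$ is nonincreasing, by Nicholson's formula.
- On $(0,\nu]$ we have $J_\nu>0$ and $J_\nu'>0$, and $rJ_\nu'/J_\nu$ decreases.
- $J_\nu(\nu)$ and $|Y_\nu(\nu)|$ are comparable to $\nu^{-1/3}$, and $J_\nu'(\nu)$ is comparable to $\nu^{-2/3}$.
- $|J_\nu(r)|\le(er/2\nu)^\nu$.

Set $\rho=u/|w|$ for $r\le\nu$ and $\rho=1$ for $r>\nu$, and put $U=\rho|w|$. Then $\rho$ is nondecreasing and $|u|\le U\le|w|$. Moreover,

$$U|w|\le C\nu^{-2/3}\min(r,\nu)\le C\min(r,\nu)^{1/3},\qquad U\le Ce^{-c\nu}\quad(r\le\nu/2).\tag{2}$$

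Indeed, for $r\le\nu$ the Wronskian and $\operatorname{Re}(w'/w)\le0$ give $u|w|\le u/u'\le Cr\nu^{-2/3}$. For $r\ge\nu$ we have $|w(r)|^2\le|w(\nu)|^2\le C\nu^{1/3}$. The last bound in (2) follows from the fourth fact.

In §§2–5 we take $d=3$, and a subscript $\ell$ means $\nu=\ell+1/2$. For a real solution of (1), write $(\varphi,\varphi')$ as a multiple of $(u,u')\cos\delta+(v,v')\sin\delta$. This gives the variable phase equation [1]:

$$\delta'=-VQ_\ell(r,\delta),\qquad Q_\ell=(u_\ell\cos\delta+v_\ell\sin\delta)^2.\tag{3}$$

For the regular solution, $\delta(\infty)$ is the phase shift.

Fix $R\ge1$. For a potential $V$ on $[R,\infty)$ and a sequence $\beta$, let $F_\ell(\beta,V)=\delta(\infty)$, where $\delta$ solves (3) with $\delta(R)=\beta_\ell$. Define

$$(BV)_\ell=\int Vu_\ell^2\,dr,\qquad \mathcal N(\beta,V)=F(\beta,V)+BV.$$

For real $N\ge5$, let $X_N\subset C^3[R,\infty)$ and the sequence space $Y_N$ be the Banach spaces with norms

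$$\|V\|_N=\sup r^{N+1}(|V|+|V'|)+\sup r^{N+2}(|V''+4V|+|V'''+4V'|),$$

$$\|y\|_{Y_N}=\sup_\ell\,(\ell+1)^{2N}|y_\ell|.$$

Let $Y$ be the closure of the finitely supported sequences in $Y_5$. For $N>5$ the inclusion $Y_N\subset Y$ is compact.

## 3. The linearized problem

**Lemma 3.** *There is a real linear operator $T$, bounded from $Y_N$ to $X_N$ for every $N\ge5$, with these properties.*

1. *For $y\in Y_N$, the function $Ty$ is smooth, vanishes for $r\le R+2$, and has all derivatives $O(r^{-N-1})$.*
2. *$BT=I-K$, where $K:Y_5\to Y_N$ is bounded for every $N$.*

*Proof.* For a radial Schwartz function on $\mathbb R^3$, the addition theorem for spherical Bessel functions gives

$$\widehat V(p)=4\pi\sum_\ell(2\ell+1)(BV)_\ell P_\ell(1-p^2/2),\qquad 0\le p\le2.$$

Here $P_\ell$ is the Legendre polynomial, and the integral in $B$ is over $(0,\infty)$.

Let $\chi$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. With $L=\ell+1$, define radial Schwartz functions $e_\ell$ by

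$$\widehat e_\ell(p)=4\pi(2\ell+1)P_\ell(1-p^2/2)\,\chi\big(L^2(p^2-4)\big).$$

Then $Be_\ell$ is the $\ell$-th unit sequence, and

$$re_\ell(r)=\frac1{4\pi^2i}\int_{\mathbb R}p\,\widehat e_\ell(p)e^{ipr}dp.$$

Put $\Lambda=L^{-2}+|4-p^2|$. The polynomial $P_\ell(1-p^2/2)$ has degree $2\ell$ and is bounded by $1$ on $[-2,2]$. By Bernstein's inequality it is uniformly bounded on $\{2\cos\zeta:|\operatorname{Im}\zeta|\le2/L\}$. This ellipse contains the disc of radius $c\Lambda^{1/2}/L$ about each point of the support of $\widehat e_\ell$. Cauchy's estimates give

$$|\partial^j\widehat e_\ell|\le C_jL^{1+j}\Lambda^{-j/2},\qquad |\partial^j((4-p^2)\widehat e_\ell)|\le C_jL^{1+j}\Lambda^{1-j/2}.$$

The same bounds hold with an additional factor $p^a$ inside the derivative. In particular, $\sup|e_\ell|\le CL$.

For $m>1$ we have $\int\Lambda^{-m}dp\le C_mL^{2m-2}$. Integrate by parts $j$ times in the formula for $re_\ell$, and $j+1$ times in the formula for $(\partial_r^2+4)(re_\ell)$. For $r\ge1$, $a\ge0$ and $j\ge4$, we obtain

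$$r|e_\ell^{(a)}|+r^2|(e_\ell''+4e_\ell)^{(a)}|\le C_{a,j}L^{-1}(L^2/r)^j.\tag{4}$$

Let $\eta$ be smooth, equal to $0$ for $r\le R+2$ and to $1$ for $r\ge R+3$. Set $Ty=\eta\sum y_\ell e_\ell$. Use (4) with some $j>N$ when $L^2\le r$, and with $j=4$ otherwise. Since

$$\sum_LL^{-2N-1}\min\{(L^2/r)^j,(L^2/r)^4\}\le Cr^{-N},$$

the boundedness of $T$ and property 1 follow. Finally,

$$(Ky)_k=\int_0^{R+3}(1-\eta)\Big(\sum y_\ell e_\ell\Big)u_k^2\,dr.$$

By (2), this is $O(e^{-ck}\|y\|_{Y_5})$. ∎

The next lemma extracts the gain from oscillation.

**Lemma 4.** *For $V\in X_N$ and $s\ge R$,*

$$\Big|\int_R^sVu_\ell^2\,dr\Big|\le C_N\|V\|_N\,\nu^{-N-2/3}.$$

*Proof.* We may assume $\ell\ge1$ and $\|V\|_N=1$. Put $\Pi=u_\ell^2$ and $\mu=\ell(\ell+1)$. The Bessel recurrences give $|u_\ell'|+\nu|u_\ell|/r\le C(|u_{\ell-1}|+|u_{\ell+1}|)$. With (1) and (2), this shows that for every $M$ and all $r\ge1$,

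$$|\Pi|+|\Pi'|+|\Pi''|\le C_M\nu^{1/3}\min(1,r/\nu)^M.\tag{5}$$

The free equation also gives $\Pi'''+4\Pi'=(4\mu/r)(\Pi/r)'$.

Let $h=-r^2V'/4$. Then

$$h,\ h'=O(r^{1-N}),\qquad h''+4h=O(r^{-N}),\qquad V-r^{-1}(h/r)'=O(r^{-N-2}).$$

Integration by parts yields

$$\int_R^s\frac{(h/r)'}{r}\Pi\,dr=\Big[\frac{h\Pi}{r^2}-\frac{h\Pi''-h'\Pi'}{4\mu}\Big]_R^s-\frac1{4\mu}\int_R^s(h''+4h)\Pi'\,dr.$$

By (5), each term on the right is $O(\nu^{1/3-N-1})$. So is $\int_R^\infty r^{-N-2}\Pi\,dr$. ∎

## 4. The outer coating

**Lemma 5.** *There is $\varepsilon_0>0$, independent of $N$ and $\ell$, with the following property. Let $V\in X_N$ and $\beta_\ell$ be complex, with $\|V\|_5<\varepsilon_0$ and $|\beta_\ell|<\rho_\ell(R)$. Then the solution of (3) exists on $[R,\infty)$, satisfies $|\delta|\le2\rho_\ell$, and*

$$|\mathcal N_\ell(\beta,V)|\le C_N(1+\|V\|_N)^2\,\nu^{-2N-1/3}.$$

*Proof.* For $|\delta|\le2\rho$ we have $|Q|\le CU^2=C\rho U|w|$ and $|\partial_\delta Q|\le CU|w|$. As long as $|\delta|\le2\rho$, the monotonicity of $\rho$ and (2) give

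$$|\delta(r)|\le\rho(r)\Big(1+C\int_R^\infty s^{1/3}|V|\,ds\Big)\le\tfrac32\rho(r),$$

provided $\varepsilon_0$ is small. This proves the first two claims.

Put $m=\sup|\delta|$. Splitting at $r=\nu/2$ and using (2), we get

$$\int_R^\infty|V||Q-u^2|\,dr\le Ce^{-c\nu}+Cm\int_{\max(R,\nu/2)}^\infty r^{1/3}|V|\,dr.\tag{6}$$

For small $\varepsilon_0$ the last term is at most $m/2$. Also $|\beta_\ell|\le Ce^{-c\nu}$. Hence (3) and Lemma 4 give

$$m\le C_N(1+\|V\|_N)\nu^{-N-2/3}.$$

The last integral in (6) is at most $C_N\|V\|_N\nu^{1/3-N}$. Since $\mathcal N_\ell=\beta_\ell-\int V(Q-u^2)\,dr$, the estimate follows. ∎

**Proposition 6.** *Let $\delta^*$ be real and rapidly decreasing. There are a finitely supported real sequence $\beta^*$ and $\varepsilon>0$ with the following property. If $\beta$ is real and*

$$|\beta_\ell-\beta_\ell^*|\le\varepsilon\rho_\ell(R)\quad\text{for all }\ell,\tag{7}$$

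*then $F(\beta,V)=\delta^*$ for some real smooth $V$ that vanishes near $R$ and decreases rapidly with all its derivatives.*

*Proof.* We measure $\beta$ in the norm $\sup|\beta_\ell|/\rho_\ell(R)$. Call a real $V$ *admissible* if $\|V\|_5<\varepsilon_0$ and $V=Ty+\gamma$, with $y\in Y$ and $\gamma\in C_c^\infty(R,R+2)$. For such $V$,

$$F(\beta,V)=-y+Ky-B\gamma+\mathcal N(\beta,V).\tag{8}$$

*Step 1: the Fredholm property.* Let $\beta^*$ be finitely supported and let $V^*$ be admissible. The components $\mathcal N_\ell$ with $\beta^*_\ell=0$ are holomorphic near $(\beta^*,V^*)$. By Lemma 5 they define a bounded map into $Y_{5+1/6}$, and by Cauchy's estimates this map is holomorphic. The finitely many other components are smooth for real arguments.

Thus (8) is a $C^1$ map into $Y$ when $\gamma$ ranges over a finite-dimensional space. Its derivative in $y$ is $-I$ plus a compact operator.

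*Step 2: surjectivity.* Suppose also that $V^*=0$ on $[R,b]$, where $b=R+1$ or $b=R+2$. The derivative of $F_\ell$ in a direction $\gamma\in C_c^\infty(b-1,b)$ is

$$-\kappa_\ell\int\gamma\,Q_\ell(r,\beta_\ell^*)\,dr,\qquad \kappa_\ell=\exp\Big(-\int_b^\infty V^*\,\partial_\delta Q_\ell(r,\delta(r))\,dr\Big).$$

The numbers $\kappa_\ell$ are positive, and they are bounded by the proof of Lemma 5.

These derivatives form a dense subspace of $Y$. Otherwise some nonzero polynomially bounded sequence $a$ would satisfy $\sum a_\ell Q_\ell(r,\beta_\ell^*)=0$ on $(b-1,b)$. Apart from finitely many meromorphic terms, this series converges locally uniformly in $\mathbb C$, because $|u_\ell(z)|\le|z|^{\ell+1}e^{|z|}/(2\ell+1)!!$. It therefore vanishes identically.

At $r=0$, the function $Q_\ell(r,\beta^*_\ell)$ has order $2\ell+2$ if $\sin\beta_\ell^*=0$, and order $-2\ell$ otherwise. These orders are distinct and bounded below. Hence $a=0$, a contradiction.

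A finite-dimensional space of directions $\gamma$ therefore makes the derivative in $(y,\gamma)$ surjective, with finite-dimensional kernel. By the implicit function theorem, the equation $F(\beta,V)=z$ has an admissible solution for all $\beta$ near $\beta^*$ and all $z\in Y$ near $F(\beta^*,V^*)$. This solution vanishes on $[R,b-1]$.

*Step 3: the base point.* Apply Step 2 at $(0,0)$ with $b=R+2$. Take $z$ to be $\delta^*$ with its first $n$ entries replaced by zero, where $n$ is large. We get an admissible $V^*$, vanishing on $[R,R+1]$, with $F_\ell(0,V^*)=\delta_\ell^*$ for $\ell\ge n$.

Put $\beta^*_\ell=0$ for $\ell\ge n$. For $\ell<n$, define $\beta_\ell^*$ by solving (3) for $V^*$ backwards from $\delta(\infty)=\delta_\ell^*$. Then $F(\beta^*,V^*)=\delta^*$.

Now apply Step 2 at $(\beta^*,V^*)$ with $b=R+1$. It gives $\varepsilon\in(0,1)$ and, for every $\beta$ satisfying (7), an admissible solution $V=Ty+\gamma$ of $F(\beta,V)=\delta^*$.

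*Step 4: rapid decay.* By (8),

$$y=Ky-B\gamma-\delta^*+\mathcal N(\beta,V).$$

The first three terms decrease rapidly. If $y\in Y_N$, then $V\in X_N$. Lemma 5 applies to all but finitely many $\ell$ and gives $y\in Y_{N+1/6}$. So $y$ lies in every $Y_N$, and Lemma 3 completes the proof. ∎

## 5. The inner shell and the proof of Theorem 1

From now on $x=\log r$, primes denote $x$-derivatives, and $[f,h]=fh'-f'h$. For $\psi=r^{-1/2}\varphi$, equation (1) becomes

$$\psi''=(\nu^2+q)\psi,\qquad q=r^2(V-1).\tag{9}$$

Put $R_1=R_0+1$ and $R=R_0+2$. The shell below is a fine laminate, as in [3].

**Lemma 7.** *Given a core, a finitely supported real $\beta^*$ and $\varepsilon>0$, there is a real $W_1\in C_c^\infty(R_0,R_1)$ such that the phase shifts of the core together with $W_1$ have representatives $\beta_\ell$ satisfying (7).*

*Proof.* Suppose that $\ell$ is large and that the $\ell$-th solution has $\psi>0$ and $\psi'\ge0$ at $r=R_1$. Then $\zeta=\varphi_r/\varphi\ge0$ there, and $u$, $u_r$, $v$, $-v_r$ are positive. Consequently

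$$|\tan\beta_\ell|=\frac{|u_r-\zeta u|}{\zeta v-v_r}\le\max\Big(\frac{u_r}{|v_r|},\frac uv\Big)\Big|_{r=R_1}\le C(R_1/R)^{2\ell}\rho_\ell(R).$$

The last step uses the large-order asymptotics $u\sim r^{\ell+1}/(2\ell+1)!!$ and $v\sim(2\ell-1)!!\,r^{-\ell}$, and their derivatives.

Choose $n$ so large that the sign conditions $\psi>0$, $\psi'\ge0$ at $R_1$ imply (7) for every $\ell\ge n$. Require also $(n-\frac12)^2>R_1^2(1+\|V_0\|_\infty)$, where $V_0=0$ in the Dirichlet case.

Choose $\nu_*\in(n-\frac12,n+\frac12)$ so that the numbers $k_\ell=(\nu_*^2-\nu_\ell^2)^{1/2}$, $\ell<n$, are rationally independent. This is possible because these analytic functions of $\nu_*$ have distinct branch points, so each nontrivial rational relation holds only on a countable set.

Let $f_-$ be the regular solution of (9) for $V_0$ and $\nu_*$. It is positive for $r\le R_1$, since $\nu_*^2+q>0$ there. On $I=[\log R_0,\log R_1]$, consider any smooth $f>0$ that equals $f_-$ near the left endpoint and $J_{\nu_*}(e^x)$ near the right endpoint. Extend $f$ by $f_-$ to the left. On $I$ define

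$$W_1=1+r^{-2}(f''/f-\nu_*^2).$$

Then $W_1\in C_c^\infty(R_0,R_1)$. The variables $z=\psi/f$ and $p=[f,\psi]$ satisfy

$$z'=f^{-2}p,\qquad p'=(\nu^2-\nu_*^2)f^2z.\tag{10}$$

For $\ell\ge n$, both $z$ and $p$ are positive near $x=-\infty$. In the Dirichlet case they are positive just to the right of $\log R_0$. By (10) they stay positive. Since $f'>0$ at $R_1$, the sign conditions hold. So (7) holds for $\ell\ge n$, whichever $f$ we choose.

It remains to treat $\ell<n$. Fix one allowed function $f_0$, and set

$$\log f_j^2=\chi_jA\sin(jx)+(1-\chi_j)\log f_0^2.$$

Here $0\le\chi_j\le1$ are smooth cutoffs supported in the interior of $I$ and tending to $1$ there. Both $f_j^2$ and $f_j^{-2}$ converge weak-$*$ in $L^\infty(I)$ to the mean $M(A)$ of $e^{A\sin x}$. By Gronwall's inequality and the Arzelà–Ascoli theorem, the solutions of (10) converge uniformly to those of

$$z'=Mp,\qquad p'=-k_\ell^2Mz.$$

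The limit system rotates $(k_\ell z,p)$ through the angle $k_\ell M|I|$, and $M(A)$ takes every value in $[1,\infty)$. By Kronecker's theorem, we can choose $A$, and then $j$, so that the $n$ final directions are as close as we wish to any prescribed directions. At both endpoints the map $(\psi,\psi')\mapsto(z,p)$ is independent of $A$ and $j$. This gives (7) for $\ell<n$. ∎

*Proof of Theorem 1.* Take $\beta^*$ and $\varepsilon$ from Proposition 6. Take $W_1$ and $\beta$ from Lemma 7, and then $V$ from Proposition 6, extended by zero. The potential $W=W_1+V$ is Schwartz and produces the phase shifts $F(\beta,V)=\delta^*$. ∎

## 6. Proof of Theorem 2(a)

We deform $V=0$ along a vector field that preserves transparency. The field is built from products of solutions, as in the isospectral flows of [13].

Write $\nu=\sigma+i\tau$ and $\alpha=\pi(d-1)/4$. Let $c_\nu$ and $s_\nu$ be the solutions of (9) asymptotic at infinity to $r^{-1/2}\cos(r-\alpha)$ and $r^{-1/2}\sin(r-\alpha)$. They are even and entire in $\nu$, and $[c_\nu,s_\nu]=1$. Let $\psi_\nu$ be the regular solution, normalized by $\psi_\nu\sim r^\nu$ at $r=0$.

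For real $V$ and $\kappa\ge0$, write $\psi_\kappa$ as a multiple of $c_\kappa\cos\theta(\kappa)+s_\kappa\sin\theta(\kappa)$. For $V=0$ we have $\theta(\kappa)=\frac\pi2(\kappa-\nu_0)$. Thus $V$ is transparent exactly when $\theta(\nu_\ell)\equiv\ell\pi/2\pmod\pi$ for all $\ell$.

### An estimate at infinity

Let $V$ be complex and range over a bounded subset of $L^1(1,\infty)$. For $r\ge1$ and $\varphi=\sqrt r\,c_\nu$ or $\sqrt r\,s_\nu$,

$$|\varphi|^2+|\varphi_r|^2\le C\Big(1+\frac{\tau^2}{r^2}\Big)\exp\Big(\frac{\sigma^2}r+2|\sigma|\operatorname{arsinh}\frac{|\tau|}r\Big).\tag{11}$$

To see this, put $k^2=1+\tau^2/r^2$ and $\mathcal E=|\varphi_r|^2+k^2|\varphi|^2$. Then $\mathcal E(\infty)=1$, and (1) gives

$$|\partial_r\log\mathcal E|\le|\partial_r\log k^2|+|V|+\frac{\sigma^2+1/4}{r^2}+\frac{2|\sigma\tau|}{r^2k}.$$

Integration gives (11). The bound is polynomial in $\tau$ for $|\sigma|\le2$, and it is at most $Ce^{3|\sigma|}$ for $|\nu|\le r$.

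### The vector field

We use a product of Ingham's type [6]. Put $\Omega(t)=\omega(t)+\sqrt t$, $a_j=2e\,2^{-j}$ and $N_j=\lceil\Omega(2^{j+1})\rceil$. The hypothesis gives $\sum N_ja_j<\infty$. Hence

$$g(\nu)=\nu(\nu^2-1)^2e^{-3\nu}\prod_{j\ge0}\Big(\frac{1-e^{-a_j\nu}}{a_j\nu}\Big)^{N_j}$$

is entire. For $\sigma\ge-2$, the $j$-th fraction is bounded by $e^{2a_j}\min(1,2/(a_j|\nu|))$. Using the second bound for the index with $2^j\le|\nu|<2^{j+1}$, we get

$$|g(\nu)|\le C(1+|\nu|)^5e^{-3\sigma-\Omega(|\nu|)}\qquad(\sigma\ge-2).\tag{12}$$

Let $\mathcal A=e^{3x}(L^1\cap L^\infty)(-\infty,0)$, with its natural norm. Let $Z$ be the Banach space of continuous functions on $[0,\infty)$ with norm

$$\|V\|_Z=|V(0)|+\|r^2(V-V(0))\|_{\mathcal A}+\sup_{r\ge1}e^{\omega(r)}|V(r)|.$$

Define

$$\mathcal X(V)=\frac1{\pi i\,r^2}\int_{-i\infty}^{i\infty}\nu g(\nu)\,(c_\nu s_\nu)'\,d\nu.$$

This is real when $V$ is real.

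**Lemma 8.** *The map $\mathcal X:Z\to Z$ is Lipschitz on bounded sets.*

*Proof.* Allow complex $V$. For each $r>0$, the value $\mathcal X(V)(r)$ is holomorphic in $V$. By Cauchy's formula and Minkowski's inequality, it suffices to show that $\mathcal X$ is bounded on bounded sets.

*The region $r\ge1$.* The integrand is entire in $\nu$. Replace the segment $[-ir,ir]$ by the right semicircle $|\nu|=r$. On the semicircle, the factor $e^{3\sigma}$ from (11) cancels against $e^{-3\sigma}$ in (12). The whole new contour lies in $|\nu|\ge r$, and $e^{-\sqrt{|\nu|}}$ absorbs all polynomial factors. Hence $|\mathcal X(V)(r)|\le Ce^{-\omega(r)}$.

*The region $x\le0$.* Write $q=q_0e^{2x}+q_1$, where $q_0=V(0)-1$ and $q_1\in\mathcal A$. Put

$$\psi_\nu=e^{\nu x}m_\nu,\qquad m_\nu=1+p_\nu e^{2x}+n_\nu,\qquad p_\nu=\frac{q_0}{4(1+\nu)}.$$

Equation (9) becomes the Volterra equation

$$n_\nu(x)=\int_{-\infty}^xD_\nu(x-y)\big(qn_\nu+q_1+p_\nu e^{2y}q\big)(y)\,dy,\qquad D_\nu(t)=\int_0^te^{-2\nu s}ds.$$

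We need three consequences.

1. For $|\sigma|\le3/2$ we have $|D_\nu|,|D_\nu'|\le e^{3t}$. Iteration gives $|n_\nu|+|n_\nu'|\le C(1+|p_\nu|)e^{3x}$. The function $(1+\nu)m_\nu$ is holomorphic in this strip and continuous up to its boundary, as is its $x$-derivative.
2. For $\sigma=0$ we have $|D_\nu|+|D_\nu'|\le1+t$. By Young's inequality, $n_\nu$ and $n_\nu'$ are uniformly bounded in $\mathcal A$.
3. Let $\mathcal B$ be the Banach algebra of Fourier transforms of finite measures. For $\sigma=-3/2$, the functions $\tau\mapsto D_\nu(t)$ and $\tau\mapsto D_\nu'(t)$ have $\mathcal B$-norm at most $e^{3t}$, and $p_\nu\in\mathcal B$. The same iteration therefore bounds the values of $m_\nu$ and $m_\nu'$ at $x=0$ in $\mathcal B$.

Let $a(\nu)=[\psi_\nu,c_\nu]$ and $b(\nu)=[\psi_\nu,s_\nu]$, computed at $x=0$. On the imaginary axis $[\psi_{-\nu},\psi_\nu]=2\nu$, so

$$2\nu c_\nu=a(-\nu)\psi_\nu-a(\nu)\psi_{-\nu},\qquad 2\nu s_\nu=b(-\nu)\psi_\nu-b(\nu)\psi_{-\nu}.\tag{13}$$

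It follows that

$$\pi i\,r^2\mathcal X(V)=\int H(\nu)(\psi_\nu^2)'\,d\nu-\int\frac{g(\nu)}{4\nu}\big(a(\nu)b(-\nu)+a(-\nu)b(\nu)\big)(m_\nu m_{-\nu})'\,d\nu,$$

where

$$H(\nu)=\frac{g(\nu)-g(-\nu)}{4\nu}\,a(-\nu)b(-\nu).$$

By 2, (11) and (12), the second integral is a bounded multiple of $e^{2x}$ plus a bounded element of $\mathcal A$.

The zeros of $g$ remove the possible poles of $H$ at $0$ and $1$. So we may move the first integral to the line $\sigma=3/2$. There

$$(\psi_\nu^2)'=2\nu e^{3x}e^{2i\tau x}+O(|\nu|e^{5x}).$$

By 3, (11), (12) and Cauchy's estimates, $\nu H(\nu)$ on this line is a finite sum of products of a Schwartz function and an element of $\mathcal B$, with uniform bounds. Its Fourier transform is therefore bounded in $L^1\cap L^\infty$. Hence the first integral is bounded in $\mathcal A$. ∎

### The flow preserves transparency

By Lemma 8, the equation $\dot V=\mathcal X(V)$ with $V|_{t=0}=0$ has a real solution $V_t\in Z$ for small $|t|$.

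Fix $\kappa>0$ and write $\psi=\psi_\kappa=A_1c_\kappa+A_2s_\kappa$. Since $[\psi,\dot\psi]'=\dot q\psi^2$,

$$A_1\dot A_2-A_2\dot A_1=\int_{\mathbb R}r^2\mathcal X(V)\psi^2\,dx.$$

For imaginary $\nu$ and $P=c_\nu s_\nu$, equation (9) gives

$$2\psi^2P'=\Big(\psi^2P+\frac{[\psi,c_\nu][\psi,s_\nu]}{\nu^2-\kappa^2}\Big)'.$$

The expression in parentheses tends to $0$ at $-\infty$ and to $A_1A_2/(\kappa^2-\nu^2)$ at $+\infty$. Fubini's theorem applies by (11)–(13), because $\psi^2\in L^1(dx)$. Closing the contour to the right, we find

$$A_1\dot A_2-A_2\dot A_1=\frac{A_1A_2}{2\pi i}\int_{-i\infty}^{i\infty}\frac{\nu g(\nu)}{\kappa^2-\nu^2}\,d\nu=\tfrac12g(\kappa)A_1A_2.$$

Equivalently,

$$\dot\theta(\kappa)=\tfrac14\,g(\kappa)\sin2\theta(\kappa).$$

By continuity this also holds at $\kappa=0$, which is needed when $d=2$.

The initial values $\theta(\nu_\ell)=\ell\pi/2$ are equilibria, so $V_t$ is transparent. For $\kappa>1$ with $\kappa-\nu_0\notin\mathbb Z$, the right side is nonzero at $t=0$. Hence $V_t\ne0$ for small $t\ne0$. This proves (a). ∎

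## 7. Proof of Theorem 2(b)

A superscript $0$ refers to the zero potential.

*Step 1: a bound on the regular solution.* For $\sigma>0$,

$$|\psi_\nu(r)|\le C\min(r,2|\nu|)^\sigma.\tag{14}$$

Indeed, put $k^2=|\nu|^2+r^2$ and $\mathcal E=|\psi_\nu'|^2+k^2|\psi_\nu|^2$. Since $\nu^2+|\nu|^2=2\sigma\nu$, equation (9) gives

$$\big(\log(\mathcal E/k^2)\big)'\le2\sigma\frac{|\nu|}k+r|V|=2\sigma\Big(\log\frac r{|\nu|+k}\Big)'+r|V|.$$

As $r\to0$ we have $\mathcal E/k^2\sim2r^{2\sigma}$. Integration gives (14).

*Step 2: the phase shift vanishes for all large real $\nu$.* Let

$$\mathcal I(\nu)=\int_0^\infty V\psi_\nu\psi_\nu^0\,r\,dr=\lim_{x\to\infty}[\psi_\nu^0,\psi_\nu].$$

For real $\nu$, this vanishes exactly when the phase shift is zero modulo $\pi$. By transparency,

$$f(\nu)=\frac{(2e)^{-2\nu}\,\mathcal I(\nu)}{\Gamma(\nu+1)^2\sin\pi(\nu-d/2)}$$

is holomorphic for $\sigma\ge\sigma_0=(d-1)/2$.

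Stirling's formula gives $|\Gamma(\nu+1)|^{-1}\le C(e/|\nu|)^\sigma e^{\pi|\tau|/2}$. At distance at least $1/4$ from the zeros of the sine, (14) therefore gives

$$|f(\nu)|\le C\int_0^\infty r|V|\min\Big(1,\frac r{2|\nu|}\Big)^{2\sigma}dr.$$

Fix $A>0$ and put $\epsilon=e^{-A/2}$. Split the integral at $r=2\epsilon|\nu|$, and use the maximum principle in the omitted discs. We obtain

$$|f(\nu)|\le C_A\big(e^{-A\sigma}+e^{-\omega(\epsilon|\nu|)}\big)\qquad(\sigma\ge\sigma_0).$$

For a large constant $C'$, the function $h=\log^+(|f(\nu)e^{A\nu}|/C')$ vanishes on the line $\sigma=\sigma_0$ and wherever $A\sigma\le\omega(\epsilon|\nu|)$. Extended by zero, it is subharmonic in $\mathbb C$ and is $O(|\nu|)$. The set $\{h>0\}$ meets the circle $|\nu|=s$ in angular measure

$$\vartheta(s)\le\pi-2\lambda(s),\qquad \lambda(s)=\min\Big(1,\frac{\omega(\epsilon s)}{As}\Big).$$

If $h\not\equiv0$, the Carleman–Tsuji estimate for harmonic measure [17, Theorem III.67] gives $c,c',s_0>0$ such that for large $t$,

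$$\max_{|\nu|=2t}h\ \ge\ c\exp\Big(\pi\int_{s_0}^t\frac{ds}{s\vartheta(s)}\Big)\ \ge\ c't\exp\Big(\frac2\pi\int_{s_0}^t\frac{\lambda(s)}s\,ds\Big).$$

The last integral diverges as $t\to\infty$. If $\lambda<1$ eventually, this is the hypothesis. Otherwise $\lambda(s_j)=1$ for some $s_j\to\infty$, and each interval $[s_j,2s_j]$ contributes at least $1/2$. This contradicts $h=O(|\nu|)$.

Thus $fe^{A\nu}$ is bounded for every $A$. By the Phragmén–Lindelöf principle,

$$|f(\nu)|\le e^{-A(\sigma-\sigma_0)}\sup_{\sigma=\sigma_0}|f|.$$

Letting $A\to\infty$ gives $\mathcal I\equiv0$.

*Step 3: $V=0$.* This step is a case of Loeffel's uniqueness theorem [8]. We include a proof along the Borg–Marchenko lines of [2, 9].

Fix $r>0$ and consider the even entire function

$$\Phi(\nu)=(c_\nu s_\nu^0-s_\nu c_\nu^0)(r).$$

For large $|\nu|$, apply (11) at radius $|\nu|$, and then Gronwall's inequality to (9). This gives $|\Phi(\nu)|\le e^{C|\nu|\log|\nu|}$. On the imaginary axis, $\Phi$ is polynomially bounded by (11) and (9).

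For large real $\nu$, let $\tilde u$ and $\tilde w$ be the solutions of (1) asymptotic to $u$ and $w$ at infinity. Then $r|\Phi|=|\tilde uw-\tilde wu|$. By (2) and dominated convergence,

$$\epsilon_\nu:=\int_0^\infty|V|\,U|w|\,ds\to0\qquad(\nu\to\infty).$$

By Step 2, $\tilde u$ is regular at the origin. Therefore

$$\tilde u(r)=u(r)-\int_0^\infty u(\min(r,s))\,w(\max(r,s))\,V(s)\tilde u(s)\,ds,$$

$$\tilde w(r)=w(r)+\int_r^\infty\big(u(s)w(r)-u(r)w(s)\big)V(s)\tilde w(s)\,ds.$$

Since $\rho$ is nondecreasing, these integral operators have norm at most $2\epsilon_\nu$ in the norms $\sup|\cdot|/U$ and $\sup|\cdot|/|w|$, respectively. Hence $|\tilde u|\le2U$ and $|\tilde w|\le2|w|$ for large $\nu$. By (2), $\Phi(\nu)=O(\nu^{-2/3})$.

The Phragmén–Lindelöf principle in each quadrant shows that $\Phi$ is a polynomial, so $\Phi\equiv0$. Since $r$ was arbitrary, $c_\nu/s_\nu=c^0_\nu/s^0_\nu$. Differentiating in $x$ gives $s_\nu^2=(s_\nu^0)^2$, and then (9) gives $V=0$ almost everywhere. ∎
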